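\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm,top=2.5cm,bottom=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\D}{\mathsf D}
\newcommand{\BB}{\mathcal B}
\newcommand{\NN}{\mathcal N}
\newcommand{\HHH}{\mathscr H}
\newcommand{\WWW}{\mathscr W}
\newcommand{\eps}{\varepsilon}
\newcommand{\jv}{\langle v\rangle}
\renewcommand{\d}{\mathrm d}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Id}{Id}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
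\allowdisplaybreaks

\begin{document}

\title[From the Landau--Coulomb equation to Leray solutions]{From the Landau--Coulomb equation to Leray solutions of the Navier--Stokes--Fourier system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the incompressible Navier--Stokes--Fourier system from the Landau equation in the torus, globally in time and for data of arbitrary size, for the Coulomb potential and all soft potentials. The only assumption is the natural bound on the initial relative entropy. The kinetic solutions are renormalized solutions with defect measure, and their limits are Leray solutions when the data are well prepared and converge entropically. The proof rests on a Sobolev estimate in the space variable which holds for these weak solutions uniformly in the Knudsen number. For well-prepared data the convergence is strong on every bounded time interval, whether or not the fluid solution stays regular. As long as it is smooth, we also obtain a rate of convergence in relative entropy.
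\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the passage from the Landau equation to the Navier--Stokes equations, which is part of Hilbert's sixth problem. Carrapatoso, Rachid and Tristani~\cite{CRT} justified this limit in a strong sense for small and smooth data, when the linearized collision operator has a spectral gap. That condition excludes the Coulomb interaction, for which the equation was introduced. Moreover, a perturbative theory cannot follow a fluid solution past a singularity.

Both equations have global weak solutions for all data allowed by the physical a priori bounds: those of Leray for the fluid and those of Villani~\cite{Villani} for the plasma. Our purpose is to connect these two theories, as Golse and Saint-Raymond~\cite{GSR1,GSR2} did for the Boltzmann equation. In the first part of the paper we prove regularization and non-concentration estimates for weak solutions, uniformly in the Knudsen number. In the second part we deduce the hydrodynamical limit.

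\subsection{The kinetic model}

For $\eps\in(0,1/3)$, we consider the rescaled Landau equation in the unit torus,
\begin{equation}\label{eq:Landau}
\partial_t f^\eps+\frac1\eps\, v\cdot\nabla_x f^\eps=\frac1{\eps^2}\,Q(f^\eps,f^\eps)\quad\text{in}\quad \R_+\times\T^3\times\R^3,
\end{equation}
where $Q(f,f)=\Div_v(\bar a\nabla_v f-\bar b f)$. A bar denotes convolution with $f$ in velocity, and
$$
a(z)=|z|^{\gamma+2}\Big(\Id-\frac{z\otimes z}{|z|^2}\Big),\qquad b=\Div a=-2|z|^\gamma z,\qquad c=\Div b .
$$
Throughout the paper,
$$
-3\le\gamma<0 .
$$
The Coulomb potential corresponds to $\gamma=-3$, and then $c=-8\pi\delta_0$. Otherwise $c=-2(\gamma+3)|z|^\gamma$. We write $f_*=f(v_*)$, $\sigma=a(v-v_*)^{1/2}$ and
$$
\D\Phi:=\sigma\,(\nabla_v-\nabla_{v_*})\Phi ,
$$
in the sense of distributions on $\{v\ne v_*\}$. The relative entropy and the entropy dissipation are
$$
H(f|F)=\int_{\T^3\times\R^3}\Big(f\log\frac fF-f+F\Big)\d v\,\d x,\qquad
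D(f)=2\int_{\R^3\times\R^3}\big|\D\sqrt{ff_*}\big|^2\,\d v\,\d v_* .
$$
Let $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. Our standing assumption on the initial data is
\begin{equation}\label{eq:C0}
H(f^\eps_{\rm in}|M)\le C_0\,\eps^2,
\end{equation}
where $C_0$ is arbitrary. As in~\cite{GSR2}, we measure the fluctuation by
$$
g^\eps:=\frac2\eps\Big(\sqrt{f^\eps/M}-1\Big)\in\HHH:=L^2(M\,\d v\,\d x).
$$
By Lemma~\ref{lem:entropy}, $(f^\eps-M)/\eps-Mg^\eps$ tends to $0$ in $L^\infty_t L^1_{x,v}(\jv^2)$, where $\jv^2=1+|v|^2$. Our convergence results therefore carry over to the usual fluctuation in weighted $L^1$ spaces. We denote by $\NN=\operatorname{Span}\{1,v_1,v_2,v_3,|v|^2\}$ the space of collision invariants and by $\pi$ the orthogonal projector onto $\NN$ in $L^2(M\,\d v)$.

\subsection{Weak solutions and regularization for the Landau equation}

We use the notion of solution of~\cite{Villani}, with general concave renormalizations as in~\cite{AV02,AV04}.

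\begin{defi}\label{def:sol}
A nonnegative $f\in C(\R_+;L^1_{x,v}\text{-weak})$ with $f(0)=f_{\rm in}$ is a \emph{renormalized solution with defect measure} of~\eqref{eq:Landau}, or simply a \emph{solution}, if the following holds.

\smallskip\noindent
(i) Its total mass is constant, and its total energy never exceeds that of $f_{\rm in}$.

\smallskip\noindent
(ii) For all $t\ge0$, $\ H(f(t)|M)+\eps^{-2}\int_0^t\int_{\T^3}D(f)\le H(f_{\rm in}|M)$.

\smallskip\noindent
(iii) For every smooth concave $\beta$ on $[0,\infty)$ which vanishes at $0$ and is constant near infinity, $\beta''(f)\,\bar a\nabla_vf\cdot\nabla_vf$ is locally integrable and, in the sense of distributions,
\begin{multline}\label{eq:renorm}
(\eps^2\partial_t+\eps v\cdot\nabla_x)\beta(f)\ge\partial_{v_i}\partial_{v_j}\big(\bar a_{ij}\beta(f)\big)-2\partial_{v_i}\big(\bar b_i\beta(f)\big)\\
+\bar c\,\big(\beta(f)-f\beta'(f)\big)-\beta''(f)\,\bar a\nabla_vf\cdot\nabla_vf .
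\end{multline}
\end{defi}

The gradient $\nabla_vf$ is well defined for almost every $(t,x)$ by (ii) and Lemma~\ref{lem:J}. The defect measure is the difference between the two sides of~\eqref{eq:renorm}. No local conservation law is assumed. Solutions exist whenever $H(f_{\rm in}|M)<\infty$. This goes back to Lions~\cite{Lions} and Villani~\cite{Villani}, and we give the argument in the present setting in Appendix~\ref{app:existence}.

We set
$$
s:=\max(\gamma+2,0)\in[0,2),\qquad \omega_\eps:=|\log\eps|^{-(2-s)/4},
$$
so that $\omega_\eps=|\log\eps|^{-1/2}$ in the Coulomb case. Our first result is the following.

\begin{theo}\label{theo:main1}
Let $f^\eps$ be solutions of~\eqref{eq:Landau} satisfying~\eqref{eq:C0}, and let $T>0$. The following estimates hold uniformly in $\eps$.

\medskip\noindent
(i) There are functions $k^\eps$ with $k^\eps(t,x,\cdot)\in\NN$ such that
$$
\|k^\eps\|_{L^2(0,T;H^{3/20}_xL^2_v(M))}\lesssim1\qquad\text{and}\qquad\|g^\eps-k^\eps\|_{L^2(0,T;\HHH)}\lesssim\omega_\eps .
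$$
(ii) For every $\ell>1$,
$$
\int_0^T\!\!\int_{\{f^\eps>\ell M\}}M\,\d v\,\d x\,\d t\lesssim\eps^{2+\frac1{30}}
\quad\text{and}\quad
\int_0^T\!\!\int_{\{f^\eps>\ell M\}}\jv^sf^\eps\,\d v\,\d x\,\d t\lesssim\eps^2\omega_\eps^2 .
$$
\end{theo}

\subsection{The fluid model}

The limit system is
\begin{equation}\label{eq:NSF}
\left\{\begin{aligned}
\partial_tu+u\cdot\nabla_xu-\nu_1\Delta_xu&=-\nabla_x\Pi,&\qquad \Div_xu&=0,\\
\partial_t\theta+u\cdot\nabla_x\theta-\nu_2\Delta_x\theta&=0,&\nabla_x(\rho+\theta)&=0 .
\end{aligned}\right.
\end{equation}
To define the coefficients, let $\mathcal L\phi=-M^{-1}(Q(M,M\phi)+Q(M\phi,M))$ be the linearized collision operator, and let
$$
A=v\otimes v-\frac{|v|^2}3\Id,\qquad B=\frac{|v|^2-5}2\,v .
$$
If $\widetilde A$ and $\widetilde B$ are the solutions orthogonal to $\NN$ of $\mathcal L\widetilde A=A$ and $\mathcal L\widetilde B=B$ (see Lemma~\ref{lem:L}), then
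$$
\nu_1=\frac1{10}\int_{\R^3}\widetilde A:A\,M\,\d v>0,\qquad\nu_2=\frac2{15}\int_{\R^3}\widetilde B\cdot B\,M\,\d v>0 .
$$

We identify a triple $(\rho,u,\theta)$ with the element of $\NN$ given by
\begin{equation}\label{eq:ident}
\rho+u\cdot v+\theta\,\frac{|v|^2-3}2=u\cdot v+\vartheta\,\frac{|v|^2-5}2+p\,\frac{|v|^2}5,
\qquad p:=\rho+\theta,\quad\vartheta:=\theta-\tfrac25p .
\end{equation}
The three terms on the right are orthogonal in $L^2(M\,\d v)$. The space $\WWW\subset\HHH$ of \emph{well-prepared} functions consists of the triples such that $\Div_xu=0$ and $\nabla_xp=0$. The orthogonal projector $\PP$ onto $\WWW$ first applies $\pi$, and then replaces $u$ by its Leray projection and $p$ by its mean, leaving $\vartheta$ unchanged.

A \emph{weak solution} of~\eqref{eq:NSF} is a weakly continuous map $g=(\rho,u,\theta):\R_+\to\WWW$ with $u,\theta\in L^2_{\rm loc}(\R_+;H^1_x)$ which solves~\eqref{eq:NSF} in the sense of distributions. It is a \emph{Leray solution} if, for all $t\ge0$,
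$$
\frac12\|g(t)\|_\HHH^2+\int_0^t\mathcal D(g)\le\frac12\|g(0)\|_\HHH^2,\qquad
\mathcal D(g):=\nu_1\|\nabla_xu\|_{L^2}^2+\frac52\nu_2\|\nabla_x\theta\|_{L^2}^2 .
$$
Since $u\in L^2_tH^1_x$, the equation for $\theta$ can be renormalized~\cite{DPL} and $\theta$ satisfies its energy equality. The above condition is thus Leray's energy inequality for $u$.

\subsection{Hydrodynamical limit result}

Under~\eqref{eq:C0} the initial fluctuations $g^\eps_{\rm in}$ are bounded in $\HHH$, so that they converge weakly along a subsequence. Here is our main result.

\begin{theo}\label{theo:main2}
Let $-3\le\gamma<0$. Along a sequence $\eps\to0$, let $f^\eps$ be any solutions of~\eqref{eq:Landau} satisfying~\eqref{eq:C0}, with $g^\eps_{\rm in}\rightharpoonup g_{\rm in}$ in $\HHH$. There are a subsequence and a global weak solution $g$ of~\eqref{eq:NSF}, with $g(0)=\PP g_{\rm in}$, such that the following holds.

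\medskip\noindent
(i) We have $g^\eps\rightharpoonup g$ weakly-$\star$ in $L^\infty(\R_+;\HHH)$ and $\PP g^\eps\to g$ strongly in $L^2(0,T;\HHH)$ for every $T$. For every $t\ge0$, $\PP g^\eps(t)\rightharpoonup g(t)$ in $\HHH$ and
\begin{equation}\label{eq:energy}
\frac12\|g(t)\|_\HHH^2+\int_0^t\mathcal D(g)\le\liminf_{\eps\to0}\frac1{\eps^2}H(f^\eps_{\rm in}|M).
\end{equation}
(ii) If $\pi g_{\rm in}\in\WWW$, then $g^\eps\to g$ strongly in $L^2(0,T;\HHH)$ for every $T$.

\medskip\noindent
(iii) If $g_{\rm in}\in\WWW$ and $\eps^{-2}H(f^\eps_{\rm in}|M)\to\frac12\|g_{\rm in}\|^2_\HHH$, then $g$ is a Leray solution.
\end{theo}

Our proof is quantitative, and it gives a rate as long as the fluid solution is smooth. Note that $Me^{\eps\bar g}$ below is a local Maxwellian.

\begin{theo}\label{theo:main3}
Let $\bar g=(-\bar\theta,\bar u,\bar\theta)$ be a smooth solution of~\eqref{eq:NSF} on $[0,T]\times\T^3$. There is a constant $C=C(\gamma,C_0,T,\bar g)$ such that, for $\eps$ small enough, every solution of~\eqref{eq:Landau} satisfying~\eqref{eq:C0} obeys
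$$
\sup_{0\le t\le T}\frac1{\eps^2}H\big(f^\eps(t)\,\big|\,Me^{\eps\bar g(t)}\big)\le C\Big(\frac1{\eps^2}H\big(f^\eps_{\rm in}\,\big|\,Me^{\eps\bar g(0)}\big)+\omega_\eps\Big).
$$
\end{theo}

\begin{rem}
Every fluid datum of finite energy is reached. Indeed, for $g_{\rm in}\in\WWW$, the data $f^\eps_{\rm in}=M(1+\eps g_{\rm in}\one_{|g_{\rm in}|\le\eps^{-1/2}})$ satisfy the assumptions of Theorem~\ref{theo:main2}-(ii) and (iii).
\end{rem}

\begin{rem}
We do not treat $\gamma\ge0$. Our proof uses that $a(z)$ grows more slowly than $|z|^2$, and for $\gamma>0$ the energy does not even control the coefficient $\bar a$ in~\eqref{eq:renorm}. We do not claim that the exponents $3/20$ and $1/30$, or the rate $\omega_\eps$, are optimal.
\end{rem}

Let us place these results in the literature. For the Boltzmann equation, the derivation of Leray solutions from renormalized solutions was proposed by Bardos, Golse and Levermore~\cite{BGL}. After work of Lions and Masmoudi~\cite{LionsMasmoudi}, among others, it was achieved by Golse and Saint-Raymond~\cite{GSR1,GSR2}, and it was extended to soft cutoff potentials by Levermore and Masmoudi~\cite{LevMas}. The work closest to ours is that of Ars\'enio~\cite{Arsenio}, who treated the Boltzmann equation without cutoff, starting from the solutions with defect measure of~\cite{AV02}. None of these results covers the Coulomb interaction, for which the Boltzmann operator diverges. They rely on compactness arguments, and we are not aware of an analogue of Theorem~\ref{theo:main1} or Theorem~\ref{theo:main3} in that setting.

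For the Landau equation, the results known to us concern perturbative strong solutions. Guo~\cite{GuoBNS} justified the diffusive expansion for smooth solutions, including the Coulomb case. Lei and Jiang~\cite{LeiJiang} treated small smooth solutions of the Vlasov--Maxwell--Landau system. For $\gamma\ge-2$ and small data, weak convergence is due to Rachid~\cite{Rachid} and strong convergence to~\cite{CRT}. Gervais and Lods~\cite{GervaisLods} and Carrapatoso, Gallagher and Tristani~\cite{CGT} allow large fluid data, in $H^{1/2}_x$ in the latter work, for $\gamma\ge-2$ and within the life span of the strong fluid solution. The topologies in these works are stronger than ours. To our knowledge, Theorem~\ref{theo:main2} is the first derivation of~\eqref{eq:NSF} from weak solutions of the Landau equation.

We now describe the strategy. We truncate $f^\eps/M$ at a fixed level, which gives a fluctuation $w$ with $|w|\lesssim1/\eps$. There are three main points.
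\begin{itemize}
\item[--] A Fisher information estimate, localized at the truncation level, bounds all the conservation defects by the mass lying above that level. It requires no lower bound on $\bar a$ and no pointwise bound on the density, and it allows $c$ to be a Dirac mass.
\item[--] The transport equation for $w$ has a source of size $1$ in $L^2$ and a source of size $\eps$ in the space of measures. The latter is exactly compensated by the bound $|w|\lesssim1/\eps$. This gives Sobolev regularity of velocity averages, and replaces the $L^1$ averaging theory of~\cite{GSR1,GSR2,Arsenio}.
\item[--] We apply this regularity to the difference of two truncations. Together with the entropy dissipation, it shows that $\{f^\eps>\ell M\}$ is smaller, by a power of $\eps$, than the entropy alone predicts. This makes the defects vanish.
\end{itemize}

Several tools are borrowed. The moment method is that of~\cite{BGL}, and the relaxation estimate and flux decomposition for square roots follow~\cite{GSR2}. The idea of controlling the defect measure through its sign and the conservation laws comes from~\cite{Arsenio}. Our averaging lemma is proved by the method of~\cite{DLM}; averaging lemmas with the solution and the source in dual spaces appear in~\cite{AM,JLT}. Acoustic waves are filtered as in~\cite{Schochet,LionsMasmoudi}. The averaged acoustic equation used for Theorem~\ref{theo:main2}-(ii) is of the type studied in~\cite{Danchin,JiangLev}, and its derivation from the Boltzmann equation is announced in~\cite{JiangLev}.

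\subsection{Outline of the paper}
Section~\ref{sec:prelim} collects preliminary results. In Section~\ref{sec:defect} we estimate the truncated collision term and the defect measure. Theorem~\ref{theo:main1} is proved in Section~\ref{sec:reg}, and Theorems~\ref{theo:main2} and~\ref{theo:main3} in Section~\ref{sec:hydro}. The appendices deal with the existence of solutions and with the functions $\widetilde A$ and $\widetilde B$.

\section{Preliminary results}\label{sec:prelim}

We fix $T>0$ and a solution satisfying~\eqref{eq:C0}, and we drop the index $\eps$ until Section~\ref{sec:hydro}. We set
$$
\Omega=(0,T)\times\T^3,\qquad R=|\log\eps|>1,\qquad G=f/M,\qquad q=\frac2{\eps^2}\,\D\sqrt{GG_*}.
$$
The symbol $\E$ denotes integration against $M\,\d v$, or against $MM_*\,\d v\,\d v_*$ for functions of two velocities, and $\|\phi\|^2=\E[|\phi|^2]$. The total variation of a measure is $\|\cdot\|_{\mathcal M}$. Implicit constants may depend on $\gamma$, $C_0$, $T$ and on fixed truncation levels and test functions, but never on $\eps$. Gaussian integrals over $\{|v|\ge R\}$ are smaller than any power of $\eps$.

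\subsection{Entropy bounds}

In the variables $v+v_*$ and $z=v-v_*$, we have $\D=2|z|^{\gamma/2}\nabla_{\mathbf S^2}$, where the spherical gradient acts on $z/|z|$. Hence $\D$ commutes with multiplication by functions of $v+v_*$ and $|z|$, such as $MM_*$. In particular $D(f)=\frac12\eps^4\|q\|^2$, and the entropy inequality reads
\begin{equation}\label{eq:entropy}
\frac1{\eps^2}H(f(t)|M)+\frac12\int_0^t\!\!\int_{\T^3}\|q\|^2\le\frac1{\eps^2}H(f_{\rm in}|M)\le C_0 .
\end{equation}
Since $h(G):=G\log G-G+1\ge(\sqrt G-1)^2$, we also have $\|g(t)\|_\HHH^2\le4C_0$. Note that $G=1+\eps g+\eps^2g^2/4$.

For $\ell>1$, we introduce the set of bad velocities at $(t,x)$,
$$
\BB_\ell=\{v:\ G>\ell\ \text{ or }\ |v|\ge R\},
$$
and the quantities
$$
n_\ell=\frac1{\eps^2}\E\big[(\jv^sG+\jv^8)\one_{\BB_\ell}\big],\qquad N_\ell=\int_\Omega n_\ell,\qquad X=\int_\Omega\E[\jv^sg^2].
$$

\begin{lem}\label{lem:entropy}
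For every $t\ge0$,
$$
\int_{\T^3}\Big(\E[\jv^2g^2]+\frac1{\eps^2}\E\big[(\jv^2G+\jv^8)\one_{\BB_\ell}\big]\Big)\d x\lesssim R^8 .
$$
In particular $X+N_\ell\lesssim R^8$.
\end{lem}

\begin{proof}
On $\{|v|<R\}$, use $(G+1)\one_{G>\ell}\lesssim\eps^2g^2$. On $\{|v|\ge R\}$, use $\eps^2g^2\le4(G+1)$ and Young's inequality $G|v|^2/4\le h(G)+e^{|v|^2/4}$.
\end{proof}

\subsection{Collision operator}

The nonnegative measure $\mathsf k=|z|^{\gamma+2}+|z|^{\gamma+1}+|c|$ is even and locally finite, and for every $j$,
\begin{equation}\label{eq:conv}
\mathsf k*(\jv^jM)\lesssim\jv^s .
\end{equation}
The first assertion of the next lemma is a qualitative form of Desvillettes' estimate~\cite{Desvillettes}. Derivatives without a subscript are taken in $v$ until Section~\ref{sec:hydro}.

\begin{lem}\label{lem:J}
For almost every $(t,x)$ we have $\sqrt f\in H^1_{\rm loc}(\R^3)$, $\bar a\in L^\infty_{\rm loc}$ and $\bar b,\bar c\in L^3_{\rm loc}$. Moreover
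\begin{equation}\label{eq:J}
J:=\bar a\nabla f-\bar bf=\eps^2M\int_{\R^3}\sqrt{GG_*}\,\sigma q\,M_*\,\d v_*,
\end{equation}
and for every vector field $Y=Y(v)$,
\begin{equation}\label{eq:JY}
\int_{\R^3}|J\cdot Y|\,\d v\le\eps^2\|q\|\Big(\int_{\R^3}f\,\bar aY\cdot Y\,\d v\Big)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
We may assume that $f(t,x,\cdot)$ is nonzero and has finite mass, energy and dissipation. Given $v_0$, choose $0\le\phi\in C_c^\infty(\R^3\setminus\{v_0\})$ with $\int\phi\sqrt f>0$. Integrating $\D\sqrt{ff_*}\in L^2$ against $\phi(v_*)$, we find that
$$
\Big(\int_{\R^3}\sigma\,\phi_*\sqrt{f_*}\,\d v_*\Big)\nabla\sqrt f
$$
is square integrable near $v_0$. The matrix in parentheses is smooth near $v_0$, and it is positive definite because lines have measure zero. Hence $\sqrt f\in H^1_{\rm loc}$ and $f\in L^3_{\rm loc}$, which gives the assertions on the coefficients.

If $\psi\in C_c^\infty(\R^3\setminus\{0\})$ is radial, then $\Div(\psi a)=\psi b$, so that
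$$
\big((\psi a)*f\big)\nabla f-\big((\psi b)*f\big)f=2\int_{\R^3}\psi(v-v_*)\sqrt{ff_*}\,\sigma\,\D\sqrt{ff_*}\,\d v_* .
$$
Letting $\psi\uparrow1$ gives~\eqref{eq:J} by dominated convergence. The Cauchy--Schwarz inequality gives~\eqref{eq:JY}.
\end{proof}

By this lemma and the chain rule in $v$, the right-hand side of~\eqref{eq:renorm} equals
$$
\Div(\beta'(f)J)-\beta''(f)J\cdot\nabla f .
$$
By~\eqref{eq:JY} and Definition~\ref{def:sol}-(iii), the function $\one_{f\le C}(|J|+|J\cdot\nabla f|)$ is locally integrable in $(t,x,v)$ for every $C$. We can then pass to renormalizations relative to $M$.

\begin{lem}\label{lem:relative}
Let $1<\ell<\ell'$. There is a smooth concave function $\beta$, equal to the identity on $[0,\ell]$ and constant on $[\ell',\infty)$, such that every solution satisfies
$$
(\eps^2\partial_t+\eps v\cdot\nabla_x)\big(M\beta(G)\big)\ge\Div(\beta'(G)J)-\beta''(G)J\cdot\nabla G .
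$$
\end{lem}

\begin{proof}
Choose a smooth concave $\beta_1$, equal to the identity on a neighborhood of $[0,\ell]$ and constant on a neighborhood of $[\ell',\infty)$, and let $\beta_\tau=\tau\beta_1(\cdot/\tau)$. Let $j\ge0$ be smooth and supported close to $1$, with $\int j(\tau)\,\d\tau/\tau=1$. Then $\beta=\int\beta_\tau\,j(\tau)\,\d\tau/\tau$ has the required shape, and
$$
M\beta(G)=\int_0^\infty\beta_\tau(f)\,j\Big(\frac\tau M\Big)\frac{\d\tau}\tau,\qquad
\beta'(G)=\int_0^\infty\beta_\tau'(f)\,j\Big(\frac\tau M\Big)\frac{\d\tau}\tau .
$$
Given a test function $\phi\ge0$, test~\eqref{eq:renorm} for $\beta_\tau$ against $\phi\,j(\tau/M)\ge0$. The right-hand side is $-\int J\cdot\nabla[\phi\,j(\tau/M)\beta'_\tau(f)]$. It remains to integrate against $\d\tau/\tau$, which is allowed because only a compact subset of $(0,\infty)$ contributes.
\end{proof}

\subsection{Relaxation estimates}

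The operator $\mathcal L$ has no spectral gap when $\gamma<-2$. We get around this by changing the Gaussian weight slightly. Let $\eta=1/400$, and let $m$ be the probability density proportional to $M^{1+\eta}$. We denote by $\|\cdot\|_m$ the norm of $L^2(m)$ or of $L^2(mm_*)$, and by $\pi_m$ the orthogonal projector onto $\NN$ in $L^2(m)$.

For $\Phi=\Phi(v,v_*)$, we define the seminorm
$$
[\Phi]^2=\int_{\R^3\times\R^3\times\mathbf S^2}|\Phi(v',v_*')-\Phi(v,v_*)|^2\,mm_*\,\d e\,\d v\,\d v_*,
$$
where $v',v_*'=\frac12(v+v_*\pm|v-v_*|e)$. The linearized Boltzmann operator with constant kernel has a spectral gap (see for instance~\cite{BM}), which means that $\|\phi-\pi_m\phi\|_m\lesssim[\phi+\phi_*]$ for $\phi\in L^2(m)$. Since $rr_*=r+r_*-1+(r-1)(r_*-1)$ and $[\Phi]\lesssim\|\Phi\|_m$, there is an absolute constant $C_1$ such that
\begin{equation}\label{eq:relax}
\|r-\pi_mr\|_m\le C_1\big([rr_*]+\|r-1\|_m^2\big)\qquad\text{for all }r\in L^2(m).
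\end{equation}
On the other hand, $mm_*\lesssim|v-v_*|^\gamma MM_*$. The Poincar\'e inequality on $\mathbf S^2$ therefore gives
\begin{equation}\label{eq:Poincare}
\big[\sqrt{GG_*}\big]\lesssim\eps^2\|q\| .
\end{equation}

\subsection{Linearized operator}

From now on $\zeta$ denotes any component of $A$ or $B$. We recall the weak form
$$
\E[\psi\,\mathcal L\phi]=\E[\sigma\nabla\psi\cdot\D(\phi+\phi_*)]=\tfrac12\E[\D(\psi+\psi_*)\cdot\D(\phi+\phi_*)] .
$$
The following classical fact is proved in Appendix~\ref{app:L}.

\begin{lem}\label{lem:L}
There is a unique $\widetilde\zeta\perp\NN$ such that $\sqrt M\,\widetilde\zeta$ is a Schwartz function and $\mathcal L\widetilde\zeta=\zeta$.
\end{lem}

By invariance under the orthogonal group, $\E[\widetilde A_{ij}B_l]=\E[\widetilde B_lA_{ij}]=0$ and
\begin{equation}\label{eq:iso}
\E[\widetilde A_{ij}A_{kl}]=\nu_1\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big),\qquad
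\E[\widetilde B_iB_j]=\tfrac52\nu_2\delta_{ij}.
\end{equation}
Since $q$ is odd under the exchange of $v$ and $v_*$, we may define
$$
q_\zeta:=\E[q\cdot\sigma\nabla\widetilde\zeta]=\tfrac12\E[q\cdot\D(\widetilde\zeta+\widetilde\zeta_*)],\qquad\text{and then}\quad|q_\zeta|\lesssim\|q\| .
$$

\begin{lem}\label{lem:flux}
There is $K_\zeta\in L^2(MM_*)$, independent of $\eps$, such that
$$
\frac1\eps\E[\zeta g]=q_\zeta-\frac14\E[K_\zeta\,gg_*]\qquad\text{and}\qquad\E[K_\zeta\,kk_*]=-\E[\zeta k^2]\quad\text{for }k\in\NN .
$$
\end{lem}

\begin{proof}
Let
$$
K_\zeta=-2b(v-v_*)\cdot\big(\nabla\widetilde\zeta-(\nabla\widetilde\zeta)_*\big)-a(v-v_*):\big(\nabla^2\widetilde\zeta+(\nabla^2\widetilde\zeta)_*\big).
$$
For $|v-v_*|\le1$, Lemma~\ref{lem:L} and the mean value theorem give
$$
K_\zeta^2MM_*\lesssim|v-v_*|^{2\gamma+4}(M+M_*),
$$
which is integrable because $2\gamma+4\ge-2$. The region $|v-v_*|>1$ is handled directly by Lemma~\ref{lem:L}. Thus $K_\zeta\in L^2(MM_*)$.

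We integrate by parts, using cutoffs that depend only on $v+v_*$ and $|v-v_*|$. This gives $\E[K_\zeta\Phi]=\E[\D\Phi\cdot\D(\widetilde\zeta+\widetilde\zeta_*)]$ whenever $\Phi$ and $\D\Phi$ belong to $L^2(MM_*)$. Taking $\Phi=\psi(v)$ shows that $\int K_\zeta M_*\,\d v_*=\zeta$. The two identities now follow from the choices
$$
\Phi=\sqrt{GG_*}=1+\frac\eps2(g+g_*)+\frac{\eps^2}4gg_*\qquad\text{and}\qquad\Phi=(k+k_*)^2,
$$
the second of which satisfies $\D\Phi=0$.
\end{proof}

\subsection{An averaging lemma}

What matters below is that the measures enter only through their product with $\|W\|_{L^\infty}$.

\begin{lem}\label{lem:averaging}
Let $W\in L^\infty(\R\times\T^3\times\R^3)$ satisfy
$$
(\eps\partial_t+v\cdot\nabla_x)W=S_0+\Div_vS_1+\mu_0+\Div_v\mu_1,
$$
where $S_0,S_1\in L^2$ and $\mu_0,\mu_1$ are finite measures, all these objects having compact support. Then, for every Schwartz function $\phi=\phi(v)$, uniformly in $\eps>0$,
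$$
\Big\|\int_{\R^3}W\phi\,\d v\Big\|^2_{L^2_tH^{3/20}_x}\lesssim\|W\|_{L^2}^2+\sum_{i=0,1}\Big(\|S_i\|_{L^2}^2+\|W\|_{L^\infty}\|\mu_i\|_{\mathcal M}\Big).
$$
\end{lem}

\begin{proof}
Let $\Delta_j$, $j\ge0$, be the Littlewood--Paley projector onto frequencies $|\xi|\sim2^j$ in $x$, and let $\varrho_j=\Delta_j\int W\phi\,\d v$. The zero frequency is bounded by $\|W\|_{L^2}$. Set $\Lambda=2^{2j/3}$ and
$$
\mathcal RF=\Delta_j\int_{\R^3}\int_0^\infty e^{-\Lambda\tau}F(t-\eps\tau,x-\tau v,v)\,\phi(v)\,\d\tau\,\d v .
$$
Then $\varrho_j=\varrho'+\varrho''$, with $\varrho'=\mathcal R(\Lambda W+S_0+\Div_vS_1)$ and $\varrho''=\mathcal R(\mu_0+\Div_v\mu_1)$.

By Plancherel's theorem in $(t,x)$ and the bound
$$
\sup_{\alpha\in\R}\int_{\R^3}\frac{\Lambda^2|\phi(v)|^2}{\Lambda^2+(\alpha+\xi\cdot v)^2}\,\d v\lesssim\frac\Lambda{|\xi|},
$$
we have $\|\mathcal R(\Lambda W)\|_{L^2}\lesssim2^{-j/6}\|W\|_{L^2}$. In the other terms we integrate by parts in $v$. The derivative either falls on $\phi$ or produces $\tau\nabla_x$. By Minkowski's and Bernstein's inequalities, the operators $\mathcal R$ and $\mathcal R\Div_v$ thus have norm $\lesssim\Lambda^{-1}+2^j\Lambda^{-2}\lesssim2^{-j/3}$, both between $L^2$ spaces and between spaces of measures. Finally $\|\varrho_j\|_{L^\infty}\lesssim\|W\|_{L^\infty}$, and $\varrho''=\varrho_j-\varrho'$ is a function, so that
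$$
\|\varrho_j\|_{L^2}^2\le\|\varrho_j\|_{L^2}\|\varrho'\|_{L^2}+\|\varrho_j\|_{L^\infty}\|\varrho''\|_{L^1}.
$$
Hence $2^{j/3}\|\varrho_j\|^2_{L^2}$ is bounded by the right-hand side in the statement. We conclude by summing over $j$, since $3/10<1/3$.
\end{proof}

\section{Estimates on the truncated equation}\label{sec:defect}

Fix $1<\ell<\ell'$, let $\beta$ be given by Lemma~\ref{lem:relative}, and write $\BB=\BB_\ell$. Let $\chi$ be a smooth, radially nonincreasing function, equal to $1$ for $|v|\le1$ and to $0$ for $|v|\ge2$, and let $\chi_R=\chi(\cdot/R)$. The \emph{truncated fluctuation with levels $(\ell,\ell')$} is
$$
w:=\chi_R\,\frac{\beta(G)-1}\eps .
$$
It satisfies
\begin{equation}\label{eq:w}
|w|\lesssim|g|,\qquad-1\le\eps w\le\ell'-1,\qquad1+\eps w=G\quad\text{outside }\BB .
\end{equation}
By Lemma~\ref{lem:entropy}, we have for every $t\ge0$
\begin{equation}\label{eq:close}
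\int_{\T^3}\E\Big[\jv^2\Big(|w-g|+\Big|w-\frac{G-1}\eps\Big|+\Big|w-\chi_R\frac{G-1}\eps\Big|\Big)\Big]\d x\lesssim\eps R^8 .
\end{equation}
Lemma~\ref{lem:relative} gives a Radon measure $\mu\ge0$, supported in $\{|v|\le2R\}$, such that
\begin{equation}\label{eq:weq}
\begin{gathered}
(\eps\partial_t+v\cdot\nabla_x)(Mw)=\chi_R\Div\big(\eps^{-2}\beta'(G)J\big)+\eps\lambda,\\
\lambda:=\mu-\eps^{-3}\chi_R\,\beta''(G)J\cdot\nabla G .
\end{gathered}
\end{equation}

\subsection{Conservation defects}

The next estimate is pointwise in $(t,x)$. Its constant does not depend on the local density, energy or entropy.

\begin{lem}\label{lem:defect}
Let $\varphi\in\NN$. For almost every $(t,x)$,
$$
\int_{\R^3}\jv^2\chi_R|\beta''(G)J\cdot\nabla G|\,\d v+\Big|\int_{\R^3}\beta'(G)J\cdot\nabla(\chi_R\varphi)\,\d v\Big|
\lesssim\eps^3\|q\|\sqrt{n_\ell}+\eps^4R^2\|q\|^2 .
$$
\end{lem}

\begin{proof}
\textit{Step 1. Localized Fisher information.}
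Let $\varpi=\jv^2\chi_R$ and
$$
Z=\int_{\R^3}\varpi^2\beta''(G)^2f\,\bar a\nabla G\cdot\nabla G\,\d v,
$$
which is finite by Lemma~\ref{lem:J}. We write
$$
J=M\bar a\nabla G-MG\,E,\qquad E=\bar av+\bar b,\qquad\Div E=\bar b\cdot v+\operatorname{tr}\bar a+\bar c .
$$
Let $Y=\varpi^2G\beta''(G)^2\nabla G$ and $\Xi(G)=\int_0^G\tau^2\beta''(\tau)^2\,\d\tau$, so that $0\le\Xi(G)\lesssim\one_\BB$. An integration by parts gives
$$
Z=\int_{\R^3}J\cdot Y\,\d v-\int_{\R^3}\Xi(G)\Div(\varpi^2ME)\,\d v .
$$
By~\eqref{eq:JY}, the first term is $\lesssim\eps^2\|q\|R^2\sqrt Z$. For the second one, we use $f\le\ell M+f\one_\BB$ and~\eqref{eq:conv}. It is bounded by a constant times
$$
\int_\BB\jv^6M\,(\mathsf k*f)\lesssim\int_\BB\jv^6M\,(\mathsf k*M)+\int_\BB f\;\mathsf k*(\jv^6M)\lesssim\eps^2n_\ell .
$$
Therefore $Z\lesssim\eps^4R^4\|q\|^2+\eps^2n_\ell$. By~\eqref{eq:JY} again, the first integral in the statement is at most $\eps^2\|q\|\sqrt Z$, which gives the desired bound.

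\medskip\noindent
\textit{Step 2. Symmetrization.}
Let now $Y=\beta'(G)\nabla(\chi_R\varphi)$, so that $\sqrt G\,|Y|\lesssim\jv$. By~\eqref{eq:J},
$$
\int_{\R^3}J\cdot Y\,\d v=\eps^2\,\E\big[\sqrt{GG_*}\,q\cdot\sigma Y\big].
$$
If $v,v_*\notin\BB$, then $\sigma(Y-Y_*)=\sigma(\nabla\varphi-(\nabla\varphi)_*)=0$. Since $q$ is odd under the exchange of $v$ and $v_*$, the region $\BB^c\times\BB^c$ does not contribute. On its complement, $G_*\le G_*\one_\BB(v_*)+\ell\one_\BB(v)$. Hence, by~\eqref{eq:conv},
\[
\Big|\int_{\R^3}J\cdot Y\,\d v\Big|\lesssim\eps^2\|q\|\,\E\Big[\jv^2|v-v_*|^{\gamma+2}\big(G_*\one_\BB(v_*)+\one_\BB(v)\big)\Big]^{1/2}\lesssim\eps^3\|q\|\sqrt{n_\ell}.\qedhere
\]
\end{proof}

\subsection{Defect measure and source terms}

\begin{prop}\label{prop:source}
The following holds on $\Omega\times\R^3$.

\medskip\noindent
(i) $\|\jv^2\lambda\|_{\mathcal M}\lesssim\sqrt{N_\ell}+\eps R^8$.

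\medskip\noindent
(ii) For $\varphi\in\NN$, $\ \big\|\partial_t\E[\varphi w]+\eps^{-1}\Div_x\E[v\varphi w]\big\|_{\mathcal M(\Omega)}\lesssim\sqrt{N_\ell}+\eps R^8$.

\medskip\noindent
(iii) We have $\eps^{-2}\beta'(G)J=S+\eps S'$, where
$$
S=M\int_{\R^3}\sigma q\,M_*\,\d v_*,\qquad\|S\|_{L^2}\lesssim1,\qquad\|S'\|_{L^1}\lesssim\sqrt X .
$$
\end{prop}

\begin{proof}
Integrate~\eqref{eq:weq} against $\varphi/\eps$ in $v$. By Lemma~\ref{lem:defect} and~\eqref{eq:entropy},
\begin{equation}\label{eq:moment}
\partial_t\E[\varphi w]+\frac1\eps\Div_x\E[v\varphi w]=\int_{\R^3}\varphi\,\d\mu+r_\varphi,\qquad
\|r_\varphi\|_{L^1(\Omega)}\lesssim\sqrt{N_\ell}+\eps R^2 .
\end{equation}
Take $\varphi=\jv^2$ and integrate over $(t_1,t_2)\times\T^3$. Using~\eqref{eq:close}, we obtain for almost all $0<t_1<t_2<T$
$$
\int_{(t_1,t_2)\times\T^3\times\R^3}\jv^2\,\d\mu\le\frac1\eps\int_{\T^3\times\R^3}\big(f(t_2)-f(t_1)\big)\jv^2+C\big(\sqrt{N_\ell}+\eps R^8\big).
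$$
By Definition~\ref{def:sol}-(i) and weak continuity,
$$
\int f(t_2)\jv^2\le\int f_{\rm in}\jv^2\le\liminf_{t_1\to0}\int f(t_1)\jv^2 .
$$
Letting $t_1\to0$ and $t_2\to T$, we get $\|\jv^2\mu\|_{\mathcal M}\lesssim\sqrt{N_\ell}+\eps R^8$. Together with Lemma~\ref{lem:defect} and~\eqref{eq:moment}, this proves (i) and (ii).

For (iii), the Cauchy--Schwarz inequality and~\eqref{eq:conv} give $\int|S|^2\,\d v\lesssim\|q\|^2$. Moreover $|\beta'(G)\sqrt{GG_*}-1|\lesssim\eps(|g|+|g_*|)$. Hence, by~\eqref{eq:J} and~\eqref{eq:conv},
\[
\int_{\R^3}|S'|\,\d v\lesssim\E\big[|v-v_*|^{\frac\gamma2+1}|q|(|g|+|g_*|)\big]\lesssim\|q\|\,\E[\jv^sg^2]^{1/2}.\qedhere
\]
\end{proof}

\section{Regularization and non-concentration estimates}\label{sec:reg}

At this stage we only know that $X+N_\ell\lesssim R^8$. We first prove a regularity estimate with a logarithmic loss. This loss is harmless, because the estimate leads to the gain of a power of $\eps$, which in turn removes the loss.

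\subsection{Regularity of velocity averages}

\begin{lem}\label{lem:reg}
Let $w$ be a truncated fluctuation with levels $(\ell,\ell')$, and let $k=\pi_mw$. Then
\begin{equation}\label{eq:reg}
\|k\|^2_{L^2(0,T;H^{3/20}_xL^2_v(M))}+\int_\Omega\|k\|^{11/5}\lesssim1+\sqrt X+\sqrt{N_\ell}\lesssim R^4 .
\end{equation}
\end{lem}

\begin{proof}
Let $\alpha\in C_c^\infty(0,T)$ with $0\le\alpha\le1$ and $\|\alpha'\|_{L^1}\le2$. By~\eqref{eq:weq}, the function $W=\alpha Mw$ satisfies the equation of Lemma~\ref{lem:averaging} with
\begin{gather*}
S_0=-\alpha\nabla\chi_R\cdot S,\qquad S_1=\alpha\chi_RS,\\
\mu_0=\eps\big(\alpha\lambda+\alpha'Mw-\alpha\nabla\chi_R\cdot S'\big),\qquad\mu_1=\eps\alpha\chi_RS' .
\end{gather*}
By~\eqref{eq:w}, $\|W\|_{L^2}\lesssim1$ and $\|W\|_{L^\infty}\lesssim1/\eps$. By Proposition~\ref{prop:source}, $\|S_i\|_{L^2}\lesssim1$ and $\|\mu_i\|_{\mathcal M}\lesssim\eps(1+\sqrt X+\sqrt{N_\ell})$. The coefficients of $k$ are averages of $Mw$ against the Schwartz functions $\varphi m/M$, $\varphi\in\NN$. Letting $\alpha\uparrow1$, we obtain the Sobolev bound.

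The other bound follows because $k$ is bounded in $L^\infty_t\HHH$, $H^{3/20}(\T^3)\subset L^{20/9}(\T^3)$, and $\int|\phi|^{11/5}\le\|\phi\|^2_{L^{20/9}}\|\phi\|^{1/5}_{L^2}$.
\end{proof}

\subsection{Non-concentration}

To return from $m$ to $M$, we use the following remark. If $0\le\phi\lesssim\jv^4$, then
\begin{equation}\label{eq:weight}
\int_{\R^3}\phi\,M^{1-\eta}\,\d v\lesssim\eps^{-1/50}\int_{\R^3}\phi\,m\,\d v+\eps^3 .
\end{equation}
Indeed, $M^{1-\eta}\le\eps^{-8\eta}M^{1+\eta}$ where $M\ge\eps^4$, and $M^{1-\eta}\le\eps^3M^{1/4-\eta}$ elsewhere.

\begin{prop}\label{prop:nonconc}
Let $\ell>1$ and $y=\int_{\BB_\ell}m\,\d v$. Then
$$
\int_\Omega y\lesssim\eps^{2+\frac1{18}},\qquad\int_\Omega\int_{\BB_\ell}M^{1-\eta}\lesssim\eps^{2+\frac1{30}},\qquad N_\ell\lesssim\omega_\eps^2 .
$$
\end{prop}

\begin{proof}
Let $y_0$ be the $m$-measure of $\{G>\ell,\ |v|<R\}$. Then $y\le y_0+C\eps^3$.

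\medskip\noindent
\textit{Step 1. Use of the transport.}
Let $w$ and $w_1$ be truncated fluctuations with levels $(\ell,\ell')$ and $(\ell_1,\ell_1')$, where $1<\ell_1<\ell_1'<\ell<\ell'$. The first truncation of $G$ is at least $\min(G,\ell)$, and the second one is at most $\min(G,\ell_1')$. Thus
$$
\eps(w-w_1)\ge(\ell-\ell_1')\,\chi_R\one_{G>\ell},
$$
and so $y_0\lesssim\eps(\|\pi_mw\|+\|\pi_mw_1\|)$. Lemma~\ref{lem:reg} gives
\begin{equation}\label{eq:y1}
\int_\Omega y_0^{11/5}\lesssim\eps^{11/5}R^4 .
\end{equation}

\noindent
\textit{Step 2. Use of the dissipation.}
Let $r=\sqrt G$. By~\eqref{eq:relax} and~\eqref{eq:Poincare}, $\|r-\pi_mr\|_m\lesssim\eps^2(\|q\|+\|g\|^2)$. As $\NN$ has finite dimension, $\|\pi_m(r-1)\|_{L^4(m)}\lesssim\eps\|g\|$. We take the $L^2(m)$ norm of $r-1=(r-\pi_mr)+\pi_m(r-1)$ on the set defining $y_0$ and find
$$
(\sqrt\ell-1)\,y_0^{1/2}\lesssim\eps^2(\|q\|+\|g\|^2)+\eps\|g\|\,y_0^{1/4}.
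$$
By Young's inequality the last term can be absorbed. Hence
\begin{equation}\label{eq:y2}
\int_\Omega y_0^{1/2}\lesssim\eps^2 .
\end{equation}
H\"older's inequality, \eqref{eq:y1} and~\eqref{eq:y2} now give
$$
\int_\Omega y_0\le\Big(\int_\Omega y_0^{1/2}\Big)^{\frac{12}{17}}\Big(\int_\Omega y_0^{11/5}\Big)^{\frac5{17}}\lesssim\eps^{2+\frac1{17}}R^{\frac{20}{17}} .
$$
This proves the first estimate. The second one follows from~\eqref{eq:weight}, since $\frac1{18}-\frac1{50}>\frac1{30}$.

\medskip\noindent
\textit{Step 3. Use of the entropy.}
On the part of $\BB_\ell$ where $G\le\ell\eps^{-1/60}M^{-\eta/2}$, we have $\jv^sGM\lesssim\eps^{-1/60}M^{1-\eta}$. On the remaining part,
$$
\log G\gtrsim R+|v|^2\gtrsim R^{1-s/2}\jv^s\qquad\text{and}\qquad G\log G\lesssim h(G).
$$
Since also $\jv^8M\lesssim M^{1-\eta}$, we conclude that $N_\ell\lesssim\eps^{1/60}+R^{s/2-1}\lesssim\omega_\eps^2$.
\end{proof}

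\subsection{Relaxation to local equilibrium}

From now on we fix the levels. Let $\delta\in(0,1)$ satisfy $C_1\sqrt{2\delta}\le1/2$, with $C_1$ as in~\eqref{eq:relax}, and take $\ell=1+\delta/2$ and $\ell'=1+\delta$. We keep the notation $w$, $k=\pi_mw$, $\BB$ and $y$ for this choice.

\begin{prop}\label{prop:relax}
We have
\begin{equation}\label{eq:strong}
\int_\Omega\E\Big[\jv^4\big(|w-k|^2+|g\one_{\BB^c}-k|^2\big)+\jv^sg^2\one_\BB\Big]\lesssim\omega_\eps^2 ,
\end{equation}
and the same estimate holds with $\pi w$ in place of $k$.
\end{prop}

\begin{proof}
\textit{Step 1.}
Let $r=1+\eps w\in[0,2]$. If none of $v,v_*,v',v_*'$ lies in $\BB$, then
$$
|r(v')r(v_*')-rr_*|\le4\big|\sqrt{G(v')G(v_*')}-\sqrt{GG_*}\big| .
$$
Otherwise the left-hand side is at most $4$. Hence $[rr_*]\lesssim\eps^2\|q\|+\sqrt y$ by~\eqref{eq:Poincare}, and~\eqref{eq:relax} yields
\begin{equation}\label{eq:absorb}
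\|w-k\|_m\le C\big(\eps\|q\|+\eps^{-1}\sqrt y\big)+C_1\eps\|k\|_m^2+C_1\eps\|w-k\|_m^2 .
\end{equation}
We claim that
\begin{equation}\label{eq:absorbed}
\|w-k\|_m\lesssim\eps\|q\|+\eps^{-1}\sqrt y+\eps\|k\|_m^2 .
\end{equation}
If $\eps\|k\|_m>\delta$, this is clear because $\|w-k\|_m\le\|w\|_m\le1/\eps$. Assume that $\eps\|k\|_m\le\delta$. Integrating $(\delta-\eps w)(1+\eps w)\ge0$ against $m$, we get
$$
\eps^2\|w\|_m^2\le\delta+\eps\Big|\int_{\R^3}w\,m\,\d v\Big|\le\delta+\eps\|k\|_m\le2\delta .
$$
The last term of~\eqref{eq:absorb} is then at most $\frac12\|w-k\|_m$, and~\eqref{eq:absorbed} follows.

\medskip\noindent
\textit{Step 2.}
Since $\eps\|k\|\lesssim1$, Lemma~\ref{lem:reg} gives
\begin{equation}\label{eq:k4}
\int_\Omega\eps^2\|k\|^4\lesssim\eps^{1/5}R^4 .
\end{equation}
By~\eqref{eq:absorbed} and Proposition~\ref{prop:nonconc}, we deduce that $\int_\Omega\|w-k\|_m^2\lesssim\eps^{1/18}$. We apply~\eqref{eq:weight} to $\phi=\eps^2|w-k|^2\lesssim\jv^4$ and obtain
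$$
\int_\Omega\E[\jv^4|w-k|^2]\lesssim\eps^{1/30}.
$$
Outside $\BB$ we have $w-g=\eps g^2/4$ and $|g|\le2|w|$. Therefore
$$
|g\one_{\BB^c}-w|^2\lesssim\eps^2w^4+\eps^{-2}\one_\BB\lesssim|w-k|^2+\eps^2k^4+\eps^{-2}\one_\BB,
$$
where we distinguished the cases $|w|\le2|w-k|$ and $|w|\le2|k|$. Finally $\E[\jv^sg^2\one_\BB]\lesssim n_\ell$. Estimate~\eqref{eq:strong} now follows from~\eqref{eq:k4} and Proposition~\ref{prop:nonconc}. The last assertion holds because $\pi w-k=\pi(w-k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main1}]
Part (ii) is contained in Proposition~\ref{prop:nonconc}. By~\eqref{eq:strong}, we have $\|g-k\|_{L^2(0,T;\HHH)}\lesssim\omega_\eps$ and $X\lesssim1$. Since $N_\ell\lesssim1$, the first inequality in~\eqref{eq:reg} gives (i) with $k^\eps=k$.
\end{proof}

\section{Hydrodynamical limit}\label{sec:hydro}

\subsection{Reformulation of the hydrodynamical problem}

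We denote by $\rho^\eps,u^\eps,\theta^\eps,p^\eps,\vartheta^\eps$ the fields associated with $\pi w$ through~\eqref{eq:ident}. They are bounded in $L^\infty_tL^2_x$. In this section, $O(\omega_\eps)$ stands for a measure on $\Omega$ of total variation $\lesssim\omega_\eps$. We set $\Sigma(u)=\nabla_xu+(\nabla_xu)^\top-\frac23(\Div_xu)\Id$.

\begin{prop}\label{prop:approx}
We have
\begin{equation}\label{eq:laws}
\left\{\begin{aligned}
\partial_tu^\eps+\eps^{-1}\nabla_xp^\eps+\Div_xF_A&=O(\omega_\eps),\\
\partial_t\vartheta^\eps+\tfrac25\Div_xF_B&=O(\omega_\eps),\\
\partial_tp^\eps+\tfrac53\eps^{-1}\Div_xu^\eps+\tfrac23\Div_xF_B&=O(\omega_\eps),
\end{aligned}\right.
\end{equation}
where the fluxes $F_\zeta=\eps^{-1}\E[\zeta w]$ satisfy
\begin{equation}\label{eq:fluxes}
F_A=u^\eps\otimes u^\eps-\tfrac13|u^\eps|^2\Id+q_A+O(\omega_\eps),\qquad F_B=\tfrac52\theta^\eps u^\eps+q_B+O(\omega_\eps).
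\end{equation}
Moreover,
\begin{equation}\label{eq:NF}
\begin{aligned}
q_A+\nu_1\Sigma(u^\eps)&=\eps\partial_tr_A+\Div_xO(\omega_\eps)+O(\omega_\eps),\\
q_B+\tfrac52\nu_2\nabla_x\theta^\eps&=\eps\partial_tr_B+\Div_xO(\omega_\eps)+O(\omega_\eps),
\end{aligned}
\end{equation}
where $r_\zeta=O(\omega_\eps)$ and $r_\zeta$ is bounded in $L^\infty_tL^2_x$.
\end{prop}

\begin{proof}
System~\eqref{eq:laws} is Proposition~\ref{prop:source}-(ii) for $\varphi=v$, $(|v|^2-5)/5$ and $|v|^2/3$, combined with $N_\ell\lesssim\omega_\eps^2$.

Outside $\BB$ we have $w=g+\eps g^2/4$, and on $\BB$ we have $|\zeta||w-g|\lesssim\eps^{-1}(G+\jv^6)$. By Lemma~\ref{lem:flux},
$$
\Big|F_\zeta-q_\zeta+\frac14\E[K_\zeta gg_*]-\frac14\E[\zeta g^2\one_{\BB^c}]\Big|\lesssim n_\ell .
$$
Proposition~\ref{prop:relax} allows us to replace $g$ and $g\one_{\BB^c}$ by $\pi w$ in the quadratic terms, with an error $O(\omega_\eps)$. The second identity of Lemma~\ref{lem:flux} then gives
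$$
F_\zeta=q_\zeta+\tfrac12\E[\zeta(\pi w)^2]+O(\omega_\eps).
$$
Computing the Gaussian moments, we obtain~\eqref{eq:fluxes}.

Finally, let $\phi=\widetilde\zeta\,\chi(2v/\sqrt R)$. It is supported in $\{|v|^2\le R\}$, where $\chi_R=1$ and $M^{-1/2}\lesssim\eps^{-1/4}$. By Lemma~\ref{lem:L},
$$
\|\phi\|_{W^{1,\infty}}\lesssim\eps^{-1/4},\qquad\|\jv(\phi-\widetilde\zeta)\|+\|\jv\nabla_v(\phi-\widetilde\zeta)\|\lesssim R^{-1}\le\omega_\eps .
$$
Testing~\eqref{eq:weq} against $\phi$ gives
$$
\eps\partial_t\E[\phi w]+\Div_x\E[v\phi w]+\E[q\cdot\sigma\nabla_v\phi]=\eps\int_{\R^3}\phi\,\d\lambda-\eps\int_{\R^3}S'\cdot\nabla_v\phi\,\d v .
$$
The right-hand side has total variation $\lesssim\eps^{3/4}$, by Proposition~\ref{prop:source} and $X\lesssim1$. On the left,
$$
\E[q\cdot\sigma\nabla_v\phi]=q_\zeta+O(\omega_\eps),\qquad\E[v\phi w]=\E[v\widetilde\zeta\,\pi w]+O(\omega_\eps),
$$
and $r_\zeta:=-\E[\phi w]=O(\omega_\eps)$ because $\widetilde\zeta\perp\NN$. Since $v\,\pi w=Au^\eps+B\theta^\eps$ modulo $\NN$, formula~\eqref{eq:iso} gives~\eqref{eq:NF}.
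\end{proof}

\begin{rem}\label{rem:trace}
The equations~\eqref{eq:laws}, multiplied by a smooth function $\psi(t,x)$, may be integrated between \emph{any} two times of $[0,T]$, with an additional error $\lesssim\eps R^8\|\psi\|_{L^\infty}$. This is clear for almost all pairs of times. It extends to all of them by~\eqref{eq:close}, because $\chi_R(G-1)/\eps$ is weakly continuous in time.
\end{rem}

We shall also need two relations involving a function $\bar g=(\bar\rho,\bar u,\bar\theta)\in\WWW$. If $\bar g$ is smooth and $\eps$ is small, then
$$
H(f|Me^{\eps\bar g})=H(f|M)-\eps\int(f-M)\bar g+\int M\big(e^{\eps\bar g}-1-\eps\bar g\big).
$$
By~\eqref{eq:close}, this gives at every time
\begin{equation}\label{eq:modH}
\Big|\frac1{\eps^2}H(f|Me^{\eps\bar g})-\frac1{\eps^2}H(f|M)+(w,\bar g)_\HHH-\frac12\|\bar g\|_\HHH^2\Big|\lesssim\eps R^8 .
\end{equation}
Next, if $\bar u,\bar\theta\in H^1_x$, let $\phi=\widetilde A:\nabla_x\bar u+\widetilde B\cdot\nabla_x\bar\theta$. Expanding $\frac12\|q+\D(\phi+\phi_*)\|^2\ge0$ and using~\eqref{eq:iso}, we get
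\begin{equation}\label{eq:modD}
\int_{\T^3}\Big(\frac12\|q\|^2+2\,q_A:\nabla_x\bar u+2\,q_B\cdot\nabla_x\bar\theta\Big)\d x+\mathcal D(\bar g)\ge0 .
\end{equation}

\subsection{Proof of Theorem~\ref{theo:main2}}

We now write $g^\eps$ and $w^\eps$ for the fluctuations, and we keep the letter $g$ for the limit. Hats denote Fourier coefficients in $x$, indexed by $\xi\in2\pi\Z^3$.

\medskip\noindent
\textit{Step 1. Compactness.}
Let $c_0=\sqrt{5/3}$. For $\xi\ne0$ and $e_\xi=\xi/|\xi|$, we define the filtered acoustic modes
$$
V^\eps_{\xi,\pm}(t)=e^{\pm ic_0|\xi|t/\eps}\big(e_\xi\cdot\widehat u^\eps_\xi\pm c_0^{-1}\widehat p^\eps_\xi\big).
$$
By~\eqref{eq:laws}, up to a measure in time of mass $\lesssim\omega_\eps$,
\begin{equation}\label{eq:V}
\frac{\d}{\d t}V^\eps_{\xi,\pm}=-i|\xi|\,e^{\pm ic_0|\xi|t/\eps}\Big(\widehat F_{A,\xi}\,e_\xi\cdot e_\xi\pm\frac2{3c_0}\widehat F_{B,\xi}\cdot e_\xi\Big).
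\end{equation}
The singular terms of~\eqref{eq:laws} also disappear from the equation for $\PP w^\eps$. By~\eqref{eq:fluxes} and Remark~\ref{rem:trace}, each $V^\eps_{\xi,\pm}$ and each Fourier coefficient of $\PP w^\eps$ is therefore the sum of a bounded sequence in $H^1(0,T)$ and of a sequence tending to $0$ uniformly on $[0,T]$. After a diagonal extraction, they all converge locally uniformly on $\R_+$.

We denote the limits by $V_{\xi,\pm}(t)$ and $g(t)=(\rho,u,\theta)(t)\in\WWW$. They are bounded in $L^\infty_t\ell^2_\xi$ and in $L^\infty_t\HHH$ respectively. The map $g$ is weakly continuous, and $\rho+\theta$ is constant in time by the third equation of~\eqref{eq:laws}. By~\eqref{eq:close}, $\PP g^\eps(t)\rightharpoonup g(t)$ for every $t$. In particular $g(0)=\PP g_{\rm in}$.

By Theorem~\ref{theo:main1} and Proposition~\ref{prop:relax},
$$
\lim_{\Lambda\to\infty}\limsup_{\eps\to0}\int_0^T\sum_{|\xi|>\Lambda}\|\pi\widehat w^\eps_\xi\|^2\,\d t=0\qquad\text{and}\qquad\|g^\eps-\pi w^\eps\|_{L^2(0,T;\HHH)}\to0 .
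$$
Hence $\PP g^\eps\to g$ in $L^2(0,T;\HHH)$ and, strongly in $L^2(\Omega)$,
\begin{equation}\label{eq:twoscale}
u^\eps-u-\nabla_x\Psi\Big(t,\frac t\eps,x\Big)\to0,\qquad\theta^\eps-\theta-\frac25P\Big(t,\frac t\eps,x\Big)\to0 .
\end{equation}
Here $\Psi(t,\tau,x)$ and $P(t,\tau,x)$ have zero mean in $x$ and are given by
$$
\widehat{(\nabla_x\Psi)}_\xi=\frac12\sum_\pm e^{\mp ic_0|\xi|\tau}V_{\xi,\pm}(t)\,e_\xi,\qquad
\widehat P_\xi=\frac{c_0}2\sum_\pm\pm e^{\mp ic_0|\xi|\tau}V_{\xi,\pm}(t).
$$
Truncating these series and using the Riemann--Lebesgue lemma, we see that the weak limit of a linear or quadratic expression in $(u^\eps,\theta^\eps)$ is obtained by inserting~\eqref{eq:twoscale} and averaging over $\tau\in\R$. The same is true if the expression is multiplied by $e^{\pm ic_0|\xi|t/\eps}$. In particular $g^\eps\rightharpoonup g$.

\medskip\noindent
\textit{Step 2. The limit system.}
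The functions $q_A$ and $q_B$ are bounded in $L^2(\Omega)$. By~\eqref{eq:NF},
\begin{equation}\label{eq:qlim}
q_A\rightharpoonup-\nu_1\big(\nabla_xu+(\nabla_xu)^\top\big),\qquad q_B\rightharpoonup-\tfrac52\nu_2\nabla_x\theta\qquad\text{in }L^2(\Omega).
\end{equation}
As $\Div_xu=0$, we deduce that $u,\theta\in L^2(0,T;H^1_x)$. The acoustic profiles satisfy
$$
\partial_\tau\nabla_x\Psi+\nabla_xP=0,\qquad\partial_\tau P+c_0^2\Delta_x\Psi=0 .
$$
For their truncations to finitely many frequencies, this gives
\begin{align*}
\Div_x(\nabla_x\Psi\otimes\nabla_x\Psi)&=\tfrac12\nabla_x\big(|\nabla_x\Psi|^2-c_0^{-2}P^2\big)-c_0^{-2}\partial_\tau(P\nabla_x\Psi),\\
\Div_x(P\nabla_x\Psi)&=-\tfrac12\partial_\tau\big(|\nabla_x\Psi|^2+c_0^{-2}P^2\big).
\end{align*}
The average in $\tau$ of the first expression is a gradient, and that of the second one vanishes. Thus $\Div_x(u^\eps\otimes u^\eps)$ tends to $\Div_x(u\otimes u)$ plus a gradient, and $\Div_x(\theta^\eps u^\eps)$ tends to $\Div_x(\theta u)$. Passing to the limit in the first two equations of~\eqref{eq:laws}, the first one being tested against divergence-free fields, we obtain~\eqref{eq:NSF}.

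\medskip\noindent
\textit{Step 3. Energy inequality.}
Relative entropies are nonnegative. Hence~\eqref{eq:modH} gives, for every smooth $\bar g\in\WWW$,
$$
\liminf_{\eps\to0}\frac1{\eps^2}H(f^\eps(t)|M)\ge(g(t),\bar g)_\HHH-\frac12\|\bar g\|_\HHH^2 .
$$
The supremum of the right-hand side is $\frac12\|g(t)\|^2_\HHH$. Next we integrate~\eqref{eq:modD} in time with $\bar g=g$ and use~\eqref{eq:qlim}, which gives
$$
\liminf_{\eps\to0}\frac12\int_0^t\!\!\int_{\T^3}\|q\|^2\ge\int_0^t\mathcal D(g).
$$
Now~\eqref{eq:energy} follows from~\eqref{eq:entropy}. This proves (i), and (iii) is an immediate consequence.

\medskip\noindent
\textit{Step 4. Absence of acoustic waves.}
Assume that $\pi g_{\rm in}\in\WWW$, so that $V(0)=0$. By Step~1, assertion (ii) will follow if we prove that $V\equiv0$. We write $V_\xi=(V_{\xi,+},V_{\xi,-})$, $V_0=0$ and $|V|_\alpha^2=\sum_\xi|\xi|^{2\alpha}|V_\xi|^2$.

We multiply the Fourier coefficients of~\eqref{eq:NF} by $e^{\pm ic_0|\xi|t/\eps}$. The right-hand sides still tend to $0$ in the sense of distributions, because $r_\zeta=O(\omega_\eps)$. By~\eqref{eq:twoscale},
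$$
e^{\pm ic_0|\xi|t/\eps}\Big(\widehat q_{A,\xi}\,e_\xi\cdot e_\xi\pm\frac2{3c_0}\widehat q_{B,\xi}\cdot e_\xi\Big)\rightharpoonup-i\nu_3|\xi|V_{\xi,\pm},\qquad\nu_3:=\frac{2\nu_1+\nu_2}3 .
$$
The left-hand side is bounded in $L^2_t\ell^2_\xi$, so that $|V|_1\in L^2(0,T)$.

We can now pass to the limit in~\eqref{eq:V}, where only the resonant quadratic terms survive the average in $\tau$. An acoustic mode $\xi'$ interacting with $(u,\theta)$ is resonant only if $|\xi'|=|\xi|$. Two acoustic modes $\xi'$ and $\xi-\xi'$ are resonant only if $|\xi|=\big||\xi'|\pm|\xi-\xi'|\big|$, which forces $\xi'\in\R\xi$. With $d_\xi=|\widehat u_\xi|+|\widehat\theta_\xi|$, we obtain
$$
\Big|\frac{\d}{\d t}V_\xi+\nu_3|\xi|^2V_\xi\Big|\lesssim|\xi|\sum_{|\xi'|=|\xi|}|V_{\xi'}|\,d_{\xi-\xi'}+|\xi|\sum_{\xi'\in\R\xi}|V_{\xi'}||V_{\xi-\xi'}|=:\Gamma_\xi+\Gamma'_\xi .
$$
By the divisor bound for sums of two squares, a sphere of radius $r$ centered at $0$ contains $\lesssim r^{3/2}$ lattice points. The Cauchy--Schwarz inequality on each sphere thus gives
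$$
\sum_\xi|V_\xi|\Gamma_\xi\lesssim\|d\|_{\ell^2}|V|_{7/8}^2 .
$$
On each line through $0$, we use Young's convolution inequality and $\|V\|_{\ell^1}\lesssim\||\xi|^{3/4}V\|_{\ell^2}$. Summing over the lines, we get
$$
\sum_\xi|V_\xi|\Gamma'_\xi\lesssim|V|_0|V|_{3/4}|V|_1 .
$$
Since $\|d\|_{\ell^2}+|V|_0\lesssim1$, both sums are $\lesssim|V|_0^{1/4}|V|_1^{7/4}$, which is integrable in time. We may therefore add the energy identities of all the modes:
$$
\frac12|V(t)|_0^2+\nu_3\int_0^t|V|_1^2\le C\int_0^t|V|_0^{1/4}|V|_1^{7/4}\le\nu_3\int_0^t|V|_1^2+C\int_0^t|V|_0^2 .
$$
Gronwall's lemma gives $V\equiv0$, which completes the proof.\qed

\subsection{Proof of Theorem~\ref{theo:main3}}

Let $\mathcal E(t)=\eps^{-2}H(f^\eps(t)|Me^{\eps\bar g(t)})$. We write $\iint$ for the integral over $(0,t)\times\T^3$, and $\approx$ for equality up to an error $\lesssim\omega_\eps$, uniformly in $t\le T$. Multiplying the first and third equations of~\eqref{eq:laws} by $\eps$, we get
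\begin{equation}\label{eq:constraint}
\iint u^\eps\cdot\nabla_x\psi\approx0,\qquad\iint p^\eps\Div_xY\approx0
\end{equation}
for all smooth $\psi$ and $Y$. By~\eqref{eq:NF}, the bound on $r_\zeta$ in $L^\infty_tL^2_x$ and~\eqref{eq:constraint},
$$
I:=\iint\big(q_A:\nabla_x\bar u+q_B\cdot\nabla_x\bar\theta\big)\approx\iint\big(\nu_1u^\eps\cdot\Delta_x\bar u+\tfrac52\nu_2\vartheta^\eps\Delta_x\bar\theta\big).
$$
We have $(w^\eps,\bar g)_\HHH=\int_{\T^3}(u^\eps\cdot\bar u+\frac52\vartheta^\eps\bar\theta)$. We compute its variation with~\eqref{eq:laws}, \eqref{eq:fluxes}, Remark~\ref{rem:trace} and the equations for $\bar g$. The pressure term is negligible by~\eqref{eq:constraint}, and we find
\begin{align*}
\big[(w^\eps,\bar g)_\HHH\big]_0^t
&\approx2I+\iint\Big(u^\eps\cdot\big((u^\eps-\bar u)\cdot\nabla_x\bar u\big)+\tfrac52(\theta^\eps u^\eps-\vartheta^\eps\bar u)\cdot\nabla_x\bar\theta\Big)\\
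&\approx2I+\iint\Big((u^\eps-\bar u)^{\otimes2}:\nabla_x\bar u+\tfrac52(\theta^\eps-\bar\theta)(u^\eps-\bar u)\cdot\nabla_x\bar\theta\Big).
\end{align*}
In the second line we used~\eqref{eq:constraint} with $\psi=|\bar u|^2$, $\psi=\bar\theta^2$ and $Y=\bar\theta\bar u$.

We insert this in~\eqref{eq:modH}, together with~\eqref{eq:entropy} and the energy equality for $\bar g$. This gives
$$
\mathcal E(t)+\Big(\frac12\iint\|q\|^2+2I+\int_0^t\mathcal D(\bar g)\Big)\le\mathcal E(0)+C\int_0^t\|\pi w^\eps-\bar g\|_\HHH^2+C\omega_\eps .
$$
The term in parentheses is nonnegative by~\eqref{eq:modD}. Since $H(f|F)\ge\int(\sqrt f-\sqrt F)^2$, we have $\|g^\eps-\bar g\|_\HHH^2\lesssim\mathcal E+\eps^2$. Proposition~\ref{prop:relax} then gives
$$
\int_0^t\|\pi w^\eps-\bar g\|^2_\HHH\lesssim\int_0^t\mathcal E+\omega_\eps^2,
$$
and we conclude by Gronwall's lemma.\qed

\appendix

\section{Existence of solutions}\label{app:existence}

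We follow the compactness method of~\cite{Lions,Villani}. Let $H(f_{\rm in}|M)<\infty$. The value of $\eps$ plays no role here, and we set it to $1$.

\medskip\noindent
\textit{Step 1. Approximation.}
Let $\psi_n(z)=\chi(z/n)-\chi(2nz)$, $a^n=\psi_na$, $b^n=\Div a^n=\psi_nb$ and $c^n=\Div b^n$. Let $\kappa_n\ge0$ be even mollifiers on $\T^3$. We replace $\bar a$ by $\bar a^n=(\kappa_n\otimes a^n)*_{x,v}f^n$, and we do the same for $\bar b$ and $\bar c$. We take nonnegative data in $C_c^\infty$ which converge to $f_{\rm in}$ in $L^1(\jv^2)$, with convergence of the entropies.

All the derivatives in $(x,v)$ of the new coefficients are bounded in terms of $n$ and of the total mass. The linear theory of degenerate parabolic equations with smooth coefficients and a fixed point argument therefore give a global, smooth, rapidly decaying solution $f^n\ge0$. By symmetrization, it conserves mass and energy and satisfies the entropy identity with dissipation
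\begin{equation}\label{eq:Dn}
2\int\kappa_n(x-x_*)\,\psi_n(v-v_*)\,\big|\D\sqrt{f^n(x,v)f^n(x_*,v_*)}\big|^2\,\d v\,\d v_*\,\d x\,\d x_* .
\end{equation}
In particular, the functions $f^n(t)$ lie in a weakly compact subset of $L^1_{x,v}$.

Each $f^n$ satisfies~\eqref{eq:renorm} with equality, and the coefficients are bounded in $L^\infty_tL^1_{\rm loc}$. Testing against a cutoff, with $\beta''\le-1$ on $[0,C]$, shows that $\one_{f^n\le C}\,\bar a^n\nabla_vf^n\cdot\nabla_vf^n$ is bounded in $L^1_{\rm loc}$. Moreover, for $0\le\phi\in C_c^\infty$ and $t_1<t_2$,
$$
\int\big(\beta(f^n(t_2))-\beta(f^n(t_1))\big)\phi\ge-C_{\beta,\phi}(t_2-t_1).
$$
For $0\le\phi\le1$, we apply this to $\phi$ and to $(1-\phi)\chi(v/r)$. The errors due to $\beta$ and $r$ can be made uniformly small, and the mass is conserved. Hence the maps $t\mapsto\int f^n(t)\phi$ are equicontinuous. After extraction, $f^n\to f$ in $C([0,T];L^1\text{-weak})$ for every $T$, and $f$ satisfies Definition~\ref{def:sol}-(i).

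\medskip\noindent
\textit{Step 2. Strong convergence.}
The right-hand side of the equation for $\beta(f^n)$ is $\Div_v(\bar a^n\nabla_v\beta(f^n)-\bar b^n\beta(f^n))$ plus a bounded sequence in $L^1_{\rm loc}$, and the field under the divergence is also bounded in $L^1_{\rm loc}$. After localization, Lemma~\ref{lem:averaging} and the Aubin--Lions lemma show that the velocity averages of $\beta(f^n)$ are relatively compact in $L^1(\Omega)$. By equi-integrability, the same holds for those of $f^n$.

Fix $r>0$ and let $B_r=\{|v|\le r\}$. For $n\ge j$ we have
$$
\bar a^n\ge(\kappa_n\otimes a^j)*_{x,v}f^n,
$$
and the right-hand side tends to $a^j*_vf$ in $L^1(\Omega;C(B_r))$ as $n\to\infty$. At a point where $f(t,x,\cdot)\ne0$, the matrix $a^j*_vf$ is uniformly positive definite on $B_r$ for $j$ large. By Egorov's theorem, along a subsequence, the set of these points is exhausted by sets $U$ such that $\bar a^n\ge c_U\Id$ on $U\times B_r$ for $n$ large, with $c_U>0$.

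On such a set $\nabla_v\beta(f^n)$ is bounded in $L^2$. Thus $\beta(f^n)$ is locally uniformly close to its mollifications in $v$, and the compactness of averages gives strong compactness. Where $f(t,x,\cdot)=0$, weak convergence of nonnegative functions is already strong. Hence $f^n\to f$ in $L^1(\Omega\times\R^3)$.

\medskip\noindent
\textit{Step 3. Passage to the limit.}
We have $\sqrt{f^n}\to\sqrt f$ in $L^2$, so that
$$
\int_{\T^3}\kappa_n(x-x_*)\sqrt{f^n(x,v)f^n(x_*,v_*)}\,\d x_*\to\sqrt{ff_*}\qquad\text{in }L^1_{\rm loc}.
$$
Jensen's inequality in $x_*$ in~\eqref{eq:Dn} and weak lower semicontinuity give Definition~\ref{def:sol}-(ii).

Since $\gamma+2<2$ and the energy is bounded, the coefficients $\bar a^n,\bar b^n,\bar c^n$ converge to $\bar a,\bar b,\bar c$ in $L^1_{\rm loc}$. All the terms of~\eqref{eq:renorm} but the last one thus converge. The last one is $\bar a^n\nabla_v\Upsilon(f^n)\cdot\nabla_v\Upsilon(f^n)$, where $\Upsilon'=\sqrt{-\beta''}$. Let $\phi\ge0$ be a test function supported in $\Omega\times B_r$. On each $U\times B_r$, the gradients $\nabla_v\Upsilon(f^n)$ converge weakly in $L^2$. The lower bound on $\bar a^n$, Egorov's theorem and weak lower semicontinuity give, for every $j$,
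$$
\liminf_{n\to\infty}\int\phi\,\bar a^n\nabla_v\Upsilon(f^n)\cdot\nabla_v\Upsilon(f^n)\ge\int_{U\times B_r}\phi\,(a^j*_vf)\nabla_v\Upsilon(f)\cdot\nabla_v\Upsilon(f).
$$
Letting $j$ and $U$ increase, we obtain Definition~\ref{def:sol}-(iii).\qed

\section{Proof of Lemma~\ref{lem:L}}\label{app:L}

Let $\mathbf A=a*M$. For $\psi=\sqrt M\phi$, a direct computation (as in~\cite[Section~2.1]{CRT}) gives
\begin{gather*}
\sqrt M\,\mathcal L\phi=-\Div(\mathbf A\nabla\psi)+U\psi-L_2\psi,\qquad U=\tfrac14\mathbf Av\cdot v-\tfrac12\Div(\mathbf Av),\\
L_2\psi=\sqrt M\,\Big(v_iv_j\,a_{ij}*(\sqrt M\psi)-(a_{ii}+c)*(\sqrt M\psi)\Big).
\end{gather*}
We use the following facts from~\cite{DegondLemou,GuoLandau}, which hold for all $\gamma\ge-3$. The matrix $\mathbf A$ is smooth, its derivatives grow at most polynomially, and $\jv^\gamma\Id\lesssim\mathbf A\lesssim\jv^{\gamma+2}\Id$. We have $U\sim\frac12|v|^{\gamma+2}$ at infinity. Finally, for $\phi\perp\NN$, the quadratic form $\E[\phi\,\mathcal L\phi]$ is equivalent to
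$$
\int_{\R^3}\big(\mathbf A\nabla\psi\cdot\nabla\psi+\jv^{\gamma+2}\psi^2\big)\d v .
$$
Since $\zeta\perp\NN$, the Lax--Milgram theorem gives a unique solution $\widetilde\zeta\perp\NN$ for which this integral is finite. Then $\psi=\sqrt M\,\widetilde\zeta$ solves
$$
-\Div(\mathbf A\nabla\psi)+U\psi=\sqrt M\zeta+L_2\psi,
$$
and the right-hand side belongs to $L^2$ with every polynomial weight.

We test this equation against $\varpi^2\psi$, where $\varpi=\min(\jv,\Lambda)^j$. The commutator term involves $\mathbf A\nabla\varpi\cdot\nabla\varpi\lesssim\jv^\gamma\varpi^2$, which is absorbed by $U\varpi^2$ outside a ball independent of $\Lambda$. Letting $\Lambda\to\infty$, we find that $\psi$ belongs to $H^1$ with every polynomial weight.

If $\psi$ belongs to $H^j$ with every polynomial weight, then so does $L_2\psi$. The interior elliptic estimates on unit balls have constants that grow polynomially with the center, so they give the same property in $H^{j+1}$. By induction, $\psi$ is a Schwartz function.\qed

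\end{document}
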